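\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\def\Z{\mathbb Z}
\def\V{\mathcal V}\def\cC{\mathcal C}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cU{\mathcal U}\def\cF{\mathcal F}
\def\Pr{\mathbf P}\def\E{\mathbf E}
\def\hP{\widehat{\mathbf P}}\def\hE{\widehat{\mathbf E}}
\def\e{\varepsilon}\def\g{\gamma}\def\s{\sigma}\def\sm{\setminus}
\def\Cp{\operatorname{cap}}\def\Piv{\operatorname{Piv}}

\title{The vacant set of a random walk in high dimensions:\\
Critical exponents of the phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The vacant set of a random walk is the set of vertices it has not yet visited. On a toroidal grid with $n$ vertices and dimension $d\ge3$, the giant component of the vacant set disappears at step $u_*n$, where $u_*$ is the critical level for the vacant set of random interlacements on $\Z^d$.

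We prove that, in every sufficiently large dimension, this transition has the critical exponents of the Erd\H{o}s--R\'enyi random graph. For the vacant component of the origin in $\Z^d$, the expected size at level $u_*+\e$ is $\Theta(1/\e)$, the probability of at least $k$ vertices at level $u_*$ is $\Theta(k^{-1/2})$, and the probability of being infinite at level $u_*-\e$ is $\Theta(\e)$. Consequently the giant component on the torus has $\Theta(\e n)$ vertices at step $(1-\e)u_*n$. We also show that $u_*=\log(2d)+o(1)$ as $d\to\infty$.

The correlations of the vacant set are not summable, and the van den Berg--Kesten inequality fails for it. The proof uses a weighted form of that inequality and an induction on the length of vacant paths. It uses no lace expansion.
\end{abstract}

\section{Introduction}

Run a simple random walk on a connected graph with $n$ vertices, and let $\Gamma(t)$ be the subgraph induced by the {\em vacant set}, the vertices not visited by step $t$. As $t$ grows, $\Gamma(t)$ breaks into pieces. The guiding question is whether it does so in the same way as the random graph $G_{n,p}$ does when $p$ decreases.

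Three laws describe $G_{n,p}$ near its threshold. At $np=1-\e$ the component of a given vertex has expected size of order $1/\e$. At $np=1$ it has at least $k$ vertices with probability of order $k^{-1/2}$. At $np=1+\e$ the giant component has order $\e n$ vertices. These are the {\em mean-field} values $\gamma=1$, $\delta=2$, $\beta=1$ of the critical exponents.

For random regular graphs the comparison is well understood. The threshold was found by \v{C}ern\'y, Teixeira and Windisch \cite{CTW} and by Cooper and Frieze \cite{CF1}, and the critical window by \v{C}ern\'y and Teixeira \cite{CT}. Cooper and Frieze \cite{CF2} extended the picture to unvisited edges and to modified walks. The fine results depend on an exact description. Either $\Gamma(t)$ is a random graph with a given degree sequence or, on a tree, a vacant component is a branching process \cite{Tei}.

No such description is available for toroidal grids, where the problem was raised by Benjamini and Sznitman \cite{BS}. Sznitman \cite{Sz} introduced random interlacements to describe the local picture. Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{DGRST} proved that there is a single threshold in each dimension $d\ge3$. Their theorem does not determine the behaviour close to that threshold. Physical arguments predict mean-field exponents for $d>6$, see \cite{Wei,CDPR}. To our knowledge, no critical exponent of the vacant set has previously been determined on $\Z^d$, for any $d$.

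For independent percolation in high dimensions the three laws follow from the lace expansion of Hara and Slade \cite{HS}, together with \cite{AN,BA}. Another approach is given in \cite{DMPS}. Both rely on the van den Berg--Kesten (BK) inequality \cite{BK}. Exponents are also known for the Gaussian free field on the metric graph, a strongly correlated model with exact formulas \cite{DPR,CD}. The vacant set has neither advantage. Its correlations decay like $|x|^{2-d}$, so disjoint vacant paths attract each other at all distances.

In this paper we prove all three laws for the vacant set when $d$ is large.

\medskip\noindent{\bf Notation.}\\
A {\em path} is a self-avoiding nearest-neighbour path, possibly a single vertex. Its length is its number of edges. A function on $\Z^d$ is {\em symmetric} if it is invariant under permutations and sign changes of the coordinates. We write $\|\cdot\|_q$ for the $\ell^q$ norm and $*$ for convolution. The letters $\ell,L$ always denote powers of two, with $L=\infty$ allowed.

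Constants $c,C$ may depend on the parameters $M,a$ introduced below, but not on $d,u,\ell,L$. Constants $c_d,C_d$ may depend on $d$. In the proofs, $d$ is large in terms of $M$ and $a$, and $o(1)$ tends to zero as $d\to\infty$, uniformly in $u,\ell,L$. On the torus, {\em with high probability} (w.h.p.) refers to $n\to\infty$ with $d$ fixed.

\subsection{Random interlacements: Structure of the vacant set}

Random interlacements at level $u$ form a Poisson process $\omega$ of doubly infinite trajectories in $\Z^d$, with intensity $u\nu$, see \cite{Sz}. The $\nu$-measure of the trajectories meeting a finite set $A$ is
\[
\Cp(A)=\sum_{x\in A}\Pr(\text{simple random walk from $x$ never returns to }A).
\]
The vacant set $\V$ consists of the vertices on no trajectory, so $\Pr_u(A\subseteq\V)=e^{-u\Cp(A)}$. Let $\cC$ be the component of the origin in $\V$, empty if $0\notin\V$. Put
\[
\theta(u)=\Pr_u(|\cC|=\infty),\qquad \chi(u)=\E_u|\cC|,\qquad u_*=\inf\{u:\theta(u)=0\}.
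\]
From now on $\Gamma(t)$ refers to a walk with uniform start on $(\Z/N\Z)^d$, with $n=N^d$, and $C_1(t)$ is its largest component. The following is known.

\begin{theorem}\label{known}
Let $d\ge3$.
\begin{enumerate}[(i)]
\item \cite{Sz,SS,Sz2} $0<u_*<\infty$, and $u_*/\log d\to1$ as $d\to\infty$.
\item \cite{Win} Seen from a fixed vertex, the vacant set of the torus at step $\lfloor un\rfloor$ converges in distribution on finite sets to $\V$ at level $u$.
\item \cite{DGRST} If $u>u_*$ then w.h.p. $|C_1(un)|$ is at most a power of $\log n$. If $u<u_*$ and $\eta>0$ then w.h.p. $|C_1(un)|\ge(\theta(u)-\eta)n$.
\end{enumerate}
\end{theorem}

Our main result is the next theorem. Its proof is completed in Section \ref{main}, and does not use Theorem \ref{known}.

\begin{theorem}\label{exps}
There is $d_0$ such that the following hold for all $d\ge d_0$, $0<\e\le1$ and $k\ge1$, with positive constants $c_d,C_d$.
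\begin{enumerate}[(i)]
\item $c_d/\e\le\chi(u_*+\e)\le C_d/\e$.
\item $c_dk^{-1/2}\le\Pr_{u_*}(|\cC|\ge k)\le C_dk^{-1/2}$.
\item $c_d\,\e\le\theta(u_*-\e)\le C_d\,\e$.
\item $u_*=\log(2d)+o(1)$ as $d\to\infty$. Thus the critical density of vacant vertices is $(1+o(1))/2d$.
\end{enumerate}
\end{theorem}

\subsection{Toroidal grids: Structure of the vacant set}

\begin{theorem}\label{torus}
Fix $d\ge d_0$ and $0<\e\le1/u_*$, and let $t^*=u_*n$.
\begin{enumerate}[(i)]
\item At step $(1-\e)t^*$, w.h.p. $c_d\,\e n\le|C_1|\le C_d\,\e n$.
\item At step $t^*$, w.h.p. $|C_1|=o(n)$. The expected proportion of vertices in components of size at least $k$ converges to a limit between $c_dk^{-1/2}$ and $C_dk^{-1/2}$.
\item At step $(1+\e)t^*$, the size of the component of a fixed vertex has a limiting distribution, with mean between $c_d/\e$ and $C_d/\e$.
\end{enumerate}
\end{theorem}

Our $d_0$ is far larger than the predicted value $7$. We do not treat the finite-size critical window of the torus, nor the unvisited edges.

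\subsection{Outline of proof methodology}

The proof is a bootstrap. Its hypothesis is that the expected number of vertices within vacant distance $\ell$ of a vacant origin is at most $M\ell$. The main steps are these.

(i) In Section \ref{unvisit} we prove a BK inequality with a correction factor, which depends on the measure of the trajectories meeting both witnesses. It lets us cut a vacant path at bounded cost, at any time where its past and future hardly interact.

(ii) In Section \ref{paths} we show that long vacant paths have many such cut times, and that their endpoints are widely spread. The two statements support each other. Cutting bounds the endpoint distribution by a convolution, and convolution flattens symmetric functions in high dimensions. In turn, a path with widely spread pieces seldom comes back near itself.

(iii) In Section \ref{pivotal} we deduce that two vacant components grown from one vertex usually do not obstruct each other. This gives a differential inequality.

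(iv) In Section \ref{main} that inequality improves the constant $M$, so the hypothesis holds down to the threshold. The exponents then follow from an entropy bound and a branching construction.

Several ideas are borrowed. The proof of Lemma \ref{BK} adapts the splitting argument of \cite{BK}. Section \ref{pivotal} follows the plan of Aizenman and Newman \cite{AN}. Intrinsic balls and their relation to $\chi$ come from \cite{KN,Sap}. The entropy argument is that of Dewan and Muirhead \cite{DM}, as used by Hutchcroft \cite{Hut}. Inductions which play spreading against self-interaction appear, for self-interacting walks, in \cite{ES,EK}.

\section{Properties of interlacements on $\Z^d$}

Throughout the proofs $1\le u\le3\log d$. Let $g(x)$ be the expected number of visits to $x$ by a simple random walk from $0$. We use the standard estimates
\begin{equation}\label{green}
g(0)=1+O(1/d),\quad \max_{|x|=1}g(x)=O(1/d),\quad \max_{|x|>1}g(x)=O(1/d^2),\quad \sum_{x\ne0}g(x)^2=O(1/d).
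\end{equation}
Let $p=p(u)=e^{-u/g(0)}$ be the probability that a vertex is vacant. Let $\hP$ be the law conditional on $0\in\V$. It is obtained by deleting the trajectories through $0$.

\paragraph{Interaction.} For finite sets $A,A'$ let $I(A,A')$ be the $\nu$-measure of the trajectories meeting both. It is subadditive in each argument. As $\Cp\{x\}=1/g(0)$ and $\Cp\{x,y\}=2/(g(0)+g(x-y))$,
\begin{equation}\label{inter}
I(A,A')\le|A|/g(0)\le|A|,\qquad I(A,A')\le2\sum_{x\in A,\,y\in A'}g(x-y).
\end{equation}
In particular one vertex contributes at most $\log(1/p)$ to $uI$. Let
\[
\cN_\ell=\{0\}\cup\{x:ug(x)>\ell^{-3}\}.
\]
By \eqref{green} and \eqref{inter},
\begin{equation}\label{nbhd}
|\cN_\ell|\le2\ell^6,\qquad uI(A,A')\le2|A||A'|\ell^{-3}\quad\text{if }A'\cap(A+\cN_\ell)=\emptyset.
\end{equation}
It is important that the exponent $6$ does not depend on $d$.

\paragraph{Poisson tools.} The following standard facts hold under both $\Pr$ and $\hP$. Increasing functions of $\V$ are positively correlated (the Harris inequality).

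To {\em test} a vertex is to reveal all trajectories through it. Suppose vertices are tested one at a time, each chosen using only what has been revealed and independent randomness. Then the trajectories missing all tested vertices are, conditionally, still a Poisson process with their original intensity.

Finally, define
\[
\phi(x)=1_{x=0}+2u\sum_{|e|=1}g(x+e)=1_{x=0}+4ud\,(g(x)-1_{x=0}).
\]
By \eqref{green}, $\phi(x)\le Cu$ for $|x|\le1$, $\phi(x)\le Cu/d$ otherwise, and $\|\phi\|_2\le d$. Let $X\ge0$ be an increasing function of $\V$. Adding a trajectory can only decrease $X$, so the Mecke formula and \eqref{inter} give
\begin{equation}\label{mecke}
\hE[X;\ \text{some trajectory visits $y$ and a neighbour of $x$}]\le(\phi(x-y)-1_{x=y})\,\hE X .
\end{equation}

\paragraph{Vacant balls.} Let $B_\ell(x)$ be the set of vertices joined to $x$ by a vacant path of length at most $\ell$. Write
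\[
B_\ell=B_\ell(0),\qquad \tau_\ell(x)=\hP(x\in B_\ell),\qquad b(\ell)=b_u(\ell)=\hE|B_\ell|.
\]
The function $b_u(\ell)$ is smooth in $u$. Raising the level by $\e$ leaves a given set of $\ell$ vertices vacant with probability at least $e^{-\e\ell}$. Hence
\begin{equation}\label{thin}
b_{u+\e}(\ell)\le b_u(\ell)\le e^{\e\ell}\,b_{u+\e}(\ell).
\end{equation}
By {\em re-rooting} we mean the identity $\E\sum_xF(0,x)=\E\sum_xF(x,0)$ for a translation covariant $F\ge0$. The bootstrap hypothesis is
\[
H(M,L):\qquad b(\ell)\le M\ell\quad\text{for all }\ell\le L.
\]
It implies $p\le M/2d$, since $b(1)\ge2dp$ by the Harris inequality.

\section{Unvisit probabilities for several sets}\label{unvisit}

\subsection{A weighted BK inequality}

For finite sets $A_1,\dots,A_k$ let
\[
\Delta(A_1,\dots,A_k)=\sum_i\Cp(A_i)-\Cp\Big(\bigcup_iA_i\Big)=\sum_iI(A_i,A_1\cup\dots\cup A_{i-1}).
\]

\begin{lemma}\label{BK}
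Let $\cF$ be a family of $k$-tuples of finite sets, each tuple satisfying $u\Delta\le t$. Let $\V_1,\dots,\V_k$ be independent copies of $\V$. Then
\[
\Pr\big(\exists(A_i)\in\cF:\ A_i\subseteq\V\ \forall i\big)\le e^t\,\Pr\big(\exists(A_i)\in\cF:\ A_i\subseteq\V_i\ \forall i\big).
\]
\end{lemma}

\begin{proof}
We may assume $\cF$ is finite. Let $\Lambda$ be the union of all its sets. For nonempty $S\subseteq\Lambda$ let $\xi_S$ indicate that no trajectory meets $\Lambda$ exactly in $S$. These are independent Bernoulli variables, with means $r_S$, say. Let $\xi^i_S$ be the corresponding variables for $\V_i$. A set $A\subseteq\Lambda$ is vacant if and only if $\xi_S=1$ for all $S$ meeting $A$.

For a given tuple let $n_S$ be the number of its sets meeting $S$. Give it the score
\[
\prod_{S:\,n_S\ge1}r_S^{\,n_S-1}\xi_S=e^{-u\Delta}\,1\{A_i\subseteq\V\ \forall i\}.
\]
For one $S$ at a time, and in all scores at once, replace the factor belonging to $S$ by $\prod_{i:A_i\cap S\ne\emptyset}\xi_S^i$. At the end the score is $1\{A_i\subseteq\V_i\ \forall i\}$. So it suffices to show that a replacement does not decrease the expected maximum score.

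Condition on the variables not belonging to $S$, and put $r=r_S$. Let $y_0$ be the largest score of a tuple with $n_S=0$, or $0$ if there is none. Among the other tuples choose one maximising $r^{n-1}y$, where $n=n_S$ and $y$ is the product of its remaining factors. If there is no such tuple, or if $r^{n-1}y\le y_0$, the old maximum is $y_0$ and the new one is at least $y_0$. Otherwise the old expectation is $(1-r)y_0+r^ny$, and the new one is at least $(1-r^n)y_0+r^ny$.
\end{proof}

\subsection{Crude bounds on the size of a ball}

Call a quantity {\em negligible} if it is at most $C_Q\ell^{-Q}$ for every $Q$.

\begin{lemma}\label{vol}
Assume $H(M,L)$ and let $\ell\le2L$. Then $b(\ell)\le C\ell^9$, and $\hE|B_\ell|^q\le C_q\ell^{16q}$ for every integer $q\ge1$. Consequently, for fixed $k$ and any event $E$,
\begin{equation}\label{trunc}
\hE[|B_\ell|^k;E]\le\ell^{17k}\,\hP(E)+\text{negligible}.
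\end{equation}
\end{lemma}

\begin{proof}
Take an ordered family of sets of size at most $q(\ell+1)$, and condition on its first vacant member being $A$. We claim that
\begin{equation}\label{first}
\E\Big[\Big|\bigcup_{x\in A}B_\ell(x)\Big|\ \Big|\ A\text{ is first}\Big]\le C_q\ell^7b(\ell).
\end{equation}
The conditioning event is $\{A\subseteq\V\}$ intersected with a decreasing event. Given $A\subseteq\V$ the trajectories form a Poisson process. So by the Harris inequality it is enough to condition on $A\subseteq\V$ alone.

On a vacant path from $A$ to $y$, let $z$ be the last vertex in $A+\cN_\ell$, and let $\g$ be the part from $z$ to $y$. By \eqref{nbhd}, $uI(A,\g)\le\log(1/p)+4q$. By Lemma \ref{BK}, the conditional probability that such a $\g$ exists is at most $e^{4q}\tau_\ell(y-z)$. Summing over $y$ and $z\in A+\cN_\ell$ proves \eqref{first}.

Apply \eqref{first} to the unions of $q$ paths of length at most $\ell$ from $0$ to $y_1,\dots,y_q$, and sum over the $y_i$. This gives
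\[
\hE|B_\ell|^{q+1}\le C_q\ell^7b(\ell)\,\hE|B_\ell|^q,\qquad b(2\ell)\le C\ell^7b(\ell)^2.
\]
The bounds on $b(\ell)$ and the moments follow. For \eqref{trunc}, split according to whether $|B_\ell|\le\ell^{17}$.
\end{proof}

If $E_x$ are the translates of an event $E_0$, re-rooting gives $\hP(\exists x\in B_\ell:E_x)\le\hE[|B_\ell|;E_0]$. Thus
\begin{equation}\label{reroot}
\hP(\exists x\in B_\ell:E_x)\le\ell^{17}\,\hP(E_0)+\text{negligible}.
\end{equation}

\section{The geometry of vacant paths}\label{paths}

\subsection{Cut times and knots}

Let $\g=(\g_0,\dots,\g_s)$ be a path. A pair $i<j$ is a {\em contact}, of {\em lag} $j-i$, if
\[
ug(\g_i-\g_j)>(j-i)^{-3}.
\]
A time $t\in\{0,\dots,s\}$ is a {\em cut time} if there is no contact with $i<t<j$. A {\em knot} is a path of length at least two whose only cut times are its ends. The cut times divide a path into {\em blocks}, each of which is a single edge or a knot. By \eqref{green}, every contact has lag greater than $d^{1/4}$. So every knot has length greater than $d^{1/4}$.

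At a cut time, the two parts of the path satisfy
\begin{equation}\label{cutI}
uI\le\log(1/p)+2\sum_{r\ge2}(r-1)r^{-3}\le\log(1/p)+1.
\end{equation}
Lemma \ref{BK} therefore gives the following rule.

\medskip\noindent{\bf Cutting rule.} {\em Consider paths from $0$ that split, at cut times, into $k$ pieces with prescribed endpoints and from prescribed families. The $\hP$-probability that one of these paths is vacant is at most $e^{k-1}\prod_iP_i$. Here $P_i$ is the probability that some allowed $i$-th piece is vacant, given that its first vertex is.}

\medskip
Say that a length has {\em scale $j$} if it lies in $(2^{j-1},2^j]$. Let $T_j(y)$ be the $\hP$-probability that a vacant path of scale $j$ joins $0$ to $y$. Let $q_j$ be the largest of the following three numbers.
\begin{enumerate}[(a)]
\item $\pi_j$, the $\hP$-probability that a vacant knot of scale $j$ starts at $0$.
\item $\|T_j\|_\infty$.
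\item The supremum over $v,w$ of the $\hP$-probability that there are two vertex-disjoint vacant paths, with total length of scale $j$, one from $0$ to some $x$ and the other from $v$ to $x+w$.
\end{enumerate}

\begin{theorem}\label{geom}
There is an absolute constant $a_0\ge100$ with the following property. Let $M\ge1$, $a\ge a_0$, and let $d$ be large in terms of $M,a$. If $H(M,L)$ holds, then $q_j\le2^{-aj}$ whenever $2^j\le2L$.
\end{theorem}

In the rest of this section we assume $H(M,L)$, and put $K=128$ and $D=64a+K$.

\subsection{Few knots imply that endpoints are spread}

The next lemma is proved in the Appendix.

\begin{lemma}\label{flat}
There is a sequence $\kappa_d\to0$ such that $\|f*f\|_2\le\kappa_d\|f\|_1\|f\|_2$ for every finitely supported symmetric $f\ge0$ on $\Z^d$ with $f(0)=0$.
\end{lemma}

\begin{lemma}\label{spread}
Let $2^j\le2L$, and suppose $\pi_i\le2^{-ai}$ for all $i\le j$.
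\begin{enumerate}[(i)]
\item $T_j=G_j+F_j$, where $G_j,F_j\ge0$ are symmetric, $\|G_j\|_2\le2^{-Dj}$ and $\|F_j\|_1\le2^{-aj/2}$. Moreover $F_j=0$ if $2^j\le d^{1/4}$.
\item Let $f_i=2^{-i}\|T_i\|_1$. If $j\ge8$ then $f_j\le C(f_{j-1}+f_{j-2}+f_{j-3})^3+4^{-j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $j$. A nonzero point has at least $2d$ symmetric images, so $\|T_j\|_2^2\le\|T_j\|_1^2/2d$. For $j\le7$ we can therefore take $G_j=T_j$.

Let $j\ge8$ and $\ell=2^j$. Let $\Pi_i(y)$ be the $\hP$-probability of a vacant knot of scale $i$ from $0$ to $y$. By \eqref{trunc}, $\|\Pi_i\|_1\le C2^{(17-a)i}$. Put
\[
\Pi=T_0+\sum_{1\le i\le j}2^i\Pi_i,\qquad S=T_{j-1}+T_{j-2}+T_{j-3}.
\]
Then $\|\Pi\|_1\le C$ and $\|S\|_1\le M\ell$. Let $E(y)$ be the $\hP$-probability of a vacant path of scale $j$ from $0$ to $y$ with a block longer than $\ell/32$. By \eqref{trunc} and \eqref{reroot}, $\|E\|_1\le C\ell^{34-a}$. Also $E=0$ if $\ell\le d^{1/4}$.

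Now take a vacant path of length $s\in(\ell/2,\ell]$ with no such block. Choose an edge with index in $(s/4,s/3]$ and an edge with index in $(2s/3,3s/4]$. There are at least $c\ell^2$ choices. Removing the two blocks containing these edges leaves three pieces, with lengths in $(\ell/16,\ell/2]$. A pair of blocks of scales $i,i'$ arises from at most $2^{i+i'}$ choices. Sum the cutting rule over the endpoints and scales of the two blocks, with weights $2^{i+i'}$. We get
\begin{equation}\label{rec}
T_j\le C\ell^{-2}\,S*S*S*\Pi*\Pi+E.
\end{equation}
Taking $\ell^1$ norms proves (ii).

Write $S=G+F$, using (i) at the three previous scales. Let $G_j$ be the pointwise minimum of $T_j$ and $C\ell^{-2}(G*G+2G*F)*S*\Pi*\Pi$, and let $F_j=T_j-G_j$. Since $F_i=0$ for $2^i\le d^{1/4}$, we have $\|F\|_1=o(1)$. Lemma \ref{flat} and Young's inequality give
\[
\|G_j\|_2\le C(\kappa_d+\|F\|_1)\|G\|_2\le o(1)\cdot3\cdot8^D\,2^{-Dj}\le2^{-Dj}.
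\]
By \eqref{rec}, $\|F_j\|_1\le C\|F\|_1^2+\|E\|_1$. This is zero if $\ell\le d^{1/4}$. Otherwise it is at most $C\ell^{34-a}\le\ell^{-a/2}$.
\end{proof}

\subsection{What a long knot, loop or bubble must contain}

Fix $\ell=2^j>d^{1/4}$, and let $m$ be the largest power of two not exceeding $\ell^{1/32}$. Thus $m$ is as large as we please. Fix a set $\cN=-\cN\supseteq\cN_\ell$ with $|\cN|\le3\ell^6$, and call $x,y$ {\em near} if $x-y\in\cN$. We need five definitions.
\begin{itemize}
\item A {\em loop} is a path whose ends differ by an element of $\cN+\cN$. A contact of lag at most $\ell$ encloses a loop.
\item A {\em bubble} is a pair of vertex-disjoint paths whose first vertices are near and whose last vertices are near. Its length is the sum of their lengths.
\item A {\em defect} is a knot, loop or bubble with length in $(m,4Km]$.
\item A path is {\em loose} if it has cut times $0=t_0<t_1<\dots<t_K$ with every $t_i-t_{i-1}$ in $(m,2m]$.
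\item A {\em ring} consists of paths $\g,\g'$ of length at most $\ell$ and a loose subpath $\alpha$ of $\g$, subject to two conditions. The first vertices of $\g$ and $\g'$ differ by an element of $\cN+\cN$, as do their last vertices; and $I(\alpha,(\g\sm\alpha)\cup\g')\le6$.
\end{itemize}
One of these objects {\em contains} another if the paths of the second are subpaths, in either direction, of paths of the first. The following lemma is deterministic.

\begin{lemma}\label{det}
Let $W$ be a knot, loop or bubble with length of scale $j$. Then $W$ contains a ring, or it contains $m^8$ vertex-disjoint defects.
\end{lemma}

\begin{proof}
Suppose it contains neither. Let $X_0$ be the vertex set of a maximal family of disjoint defects, so $|X_0|\le Cm^9$. Deleting $X_0$ leaves at most $Cm^9$ subpaths, which we call {\em stretches}. No defect can be formed from subpaths of stretches.

{\em Step 1. If a subpath of a stretch has no contact of lag greater than $m$, then its blocks have length at most $m$. Hence it is loose if its length is at least $2Km$.}

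Suppose a block is longer than $m$. Start with its first edge, and repeatedly extend this initial segment to the far end of a contact passing over its current endpoint. Each extension produces a knot and adds at most $m$ to the length. So we obtain a knot with length in $(m,2m]$, which is a defect.

{\em Step 2. No stretch contains a loop longer than $m$.}

Take a shortest such loop $\g$. It is not a defect, so it is longer than $4Km$. Delete its last vertex to get $\alpha$. By minimality and Step 1, $\alpha$ is loose. Taking $\g'$ to be the first vertex of $\g$ gives a ring, by \eqref{inter}.

It follows that Step 1 applies to every subpath of a stretch.

{\em Step 3. No bubble with its two paths in two different stretches is longer than $m$.}

A shortest such bubble is longer than $4Km$. Suppose a vertex of one path is near a vertex of the other, and they are neither the first pair nor the last pair. Then they split the bubble into two shorter bubbles, one of which is longer than $m$. This is impossible, so \eqref{inter} and \eqref{nbhd} give $I\le3$ for the two paths. The longer path is loose, and we have a ring.

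{\em Step 4. No loop or bubble contained in $W$ has a path of length at least $m^{21}$.}

Let $J$ be a stretch. By Step 3, at most $m+1$ vertices of $J$ are near any one other stretch. By Step 2, at most $m+1$ are near any one vertex of $X_0$. Let $X$ consist of $X_0$ and all these vertices, over all $J$. Then $|X|\le Cm^{19}$.

A subpath of length $m^{21}$ thus contains a subpath of length $(2K+2)m$ that avoids $X$. It lies in some stretch $J$. Within it choose $\alpha$, of length at least $2Km$, whose ends are cut times of $J$. Then $\alpha$ is loose. By \eqref{cutI}, $uI(\alpha,J\sm\alpha)\le2u+2$. By \eqref{nbhd}, $uI(\alpha,W\sm J)\le1$. So $I(\alpha,W\sm\alpha)\le5$, and the loop or bubble gives a ring. (For a loop, again take $\g'$ to be its first vertex.)

As $\ell\ge m^{32}$, Step 4 is a contradiction if $W$ is a loop or a bubble. Suppose $W$ is a knot. By Step 4 all its contacts have lag less than $m^{21}$. Some stretch is longer than $3m^{21}$, and has a cut time at least $m^{21}$ steps from both its ends. This is a cut time of $W$, a contradiction.
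\end{proof}

\subsection{Proof of Theorem \ref{geom}}

We use induction on $j$, with $\ell=2^j$.

\paragraph{Small scales.} Let $\ell\le d^{1/4}$. Then $\pi_j=0$, and $\|T_j\|_\infty\le2^{-Dj}$ by Lemma \ref{spread}. The two paths in (c) have $uI\le C\ell^2u/d\le1$, and one of them has scale $j$ or $j-1$. By Lemma \ref{BK} and a sum over $x$, the probability in (c) is at most $Cp\,b(\ell)2^{-Dj}$. This is at most $2^{-aj}$, since $b(\ell)\le C\ell^9$ and $p\le M/2d$.

\medskip
Now let $\ell>d^{1/4}$. Then $1/p\le e^u\le\ell^{12}$. Below, $C_0$ denotes absolute constants, which in particular do not depend on $a$.

Take $\cN$ to be $\cN_\ell$ together with $\pm y$ when bounding $T_j(y)$, or with $\pm v,\pm w$ in case (c). Each of the three events then gives a vacant knot, loop or bubble $W$ of scale $j$, whose paths start at prescribed points of $\cN$. We bound the probabilities of the two alternatives of Lemma \ref{det}.

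\paragraph{Rings.} Let $2^i=2m$. We have $T_i^{*K}\le K\,G_i*T_i^{*(K-1)}+F_i^{*K}$. By the cutting rule and Lemma \ref{spread}, for every $z$ the $\hP$-probability of a vacant loose path of length at most $\ell$ from $0$ to $z$ is at most
\[
e^Kb(\ell)\|T_i^{*K}\|_\infty\le C\ell^9\big(m^{K-D}+m^{-aK/2}\big)\le C\ell^{9-2a}.
\]
Consider a ring in which $\alpha$ goes from $0$ to $z$. The rest of the ring, with the two ends of $\alpha$ included, links $0$ to $z$ by three vacant paths and two jumps $v',v''\in\cN+\cN$. For given jumps, the expected number of $z$ so linked is, after re-rooting, at most
\[
\E\sum_{x\in B_\ell}|B_\ell(-v')|\,|B_\ell(x+v'')|\le\E|B_\ell|^3 .
\]
For the inequality, bound the product by the mean of the two squares, re-root the second square, and use H\"older's inequality.

The link and $\alpha$ have $I\le8$. By Lemma \ref{BK}, a vacant ring with $\alpha$ starting at $0$ has probability at most $C\ell^{C_0-2a}$. By \eqref{reroot}, a bound of the same form holds for the event that some $W$ contains a ring.

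\paragraph{Many defects.} Defects occupy nine scales, all smaller than $j$. By induction, a vacant defect starts at a given vertex with probability at most $C|\cN|^2m^{-a}$. A bubble can be regarded as starting at the first vertex of either path. So by \eqref{reroot},
\begin{equation}\label{defect}
\Pr(0\text{ lies on a vacant defect})\le\ell^{30}m^{-a}.
\end{equation}
Suppose $W$ contains $m^8$ disjoint defects. For each defect $U$ we have $|U+\cN_m|\le Cm^7$. We can therefore greedily select defects $U_1,\dots,U_K$ with $U_k\cap(U_i+\cN_m)=\emptyset$ for $i\ne k$. By \eqref{nbhd}, $I(U_i,U_k)\le1$.

We next join these defects to the origin by paths that hardly interact with them or with each other. List the vertices of $W$ in order, one path after the other. Let $x_i$ be the first vertex near $U_i$, and relabel so that $x_1,\dots,x_K$ are in order. Let $\s_i$ be the subpath of $W$ that ends at $x_i$ and starts at the last vertex, not after $x_i$, that is near
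\[
\{0\}\cup\s_1\cup U_1\cup\dots\cup\s_{i-1}\cup U_{i-1}.
\]
This is well defined because each path of $W$ starts near $0$. An interior vertex of $\s_i$ is not near any earlier $\s_k$, nor near any of $U_1,\dots,U_K$. So any two of the sets
\[
(A_1,\dots,A_{2K})=(\s_1,U_1,\dots,\s_K,U_K)
\]
have $I\le3$. Each $A_i$ meets $\cN+(\{0\}\cup A_1\cup\dots\cup A_{i-1})$. By Lemma \ref{BK}, at the cost of a factor $\ell^{C_0}$ we may look for such a tuple with $A_i\subseteq\V_i$, where the $\V_i$ are independent.

Let $Y_i(x)$ be the union of $B_\ell(y)$ over $y\in B_\ell(x)+\cN$, with balls taken in $\V_i$. It contains every defect of $\V_i$ through $x$, and every path of $\V_i$ through $x$ of length at most $\ell$. The probability that one of these balls has more than $\ell^{17}$ vertices is negligible, by re-rooting, Cauchy--Schwarz and Lemma \ref{vol}. Hence $\Pr(|Y_i(x)|>\ell^{41})$ is negligible. Define
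\[
Z_0=\cN,\qquad Z_i=Z_{i-1}\cup\bigcup_{x\in Z_{i-1}}(Y_i(x)+\cN).
\]
If the tuple exists, then by induction $A_i$ meets $Z_{i-1}$ for every $i$. The set $Z_{i-1}$ is independent of $\V_i$. So, outside an event of negligible probability, $|Z_{i-1}|\le\ell^{50i}$ for all $i\le2K$. Using \eqref{defect} at each even $i$, the tuple exists with probability at most
\[
\big(\ell^{100K+30}m^{-a}\big)^K+\text{negligible}\le C\ell^{C_0-4a}.
\]

Altogether $q_j\le C\ell^{C_0-2a}$. This is at most $\ell^{-a}$ if $a_0>C_0$ and $d$ is large. \qed

\section{Branching paths and pivotal vertices}\label{pivotal}

In this section we assume $H(M,L)$ with $L<\infty$, and take $a=a_0$. The first lemma replaces the tree-graph inequality.

\begin{lemma}\label{tree}
There is a symmetric $\Psi\ge0$ with $\|\Psi\|_1\le C$ such that $R=\tau_L*\Psi*\tau_L$ satisfies
\[
\hE[|B_\ell|;\,x\in B_L]\le b(\ell)R(x)\qquad\text{for all $\ell\le L$ and all }x.
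\]
In particular $\hE|B_L|^2\le CL^3$.
\end{lemma}

\begin{proof}
Let $y\in B_\ell$ and $x\in B_L$. There is a vacant tree with a centre $z$ and three legs, possibly trivial, ending at $0,y,x$. Their lengths are at most $\ell,\ell,L$. Any two legs $i,k$ form a path. Let $s_{ik}\ge0$ be the distance from $z$ along leg $i$ to the first cut time of that path, and let $s_i=\max_ks_{ik}$.

The {\em core} consists of the first $s_i$ edges of each leg $i$, and the {\em tails} are the remainders of the legs. If the core is not the single vertex $z$, it contains a knot through $z$ of length between $\max_is_i$ and $2L$. Let $\Psi_0(z_1,z_2,z_3)$ be the $\hP$-probability of a vacant three-legged tree with this property, with centre $0$ and tips $z_1,z_2,z_3$. By \eqref{trunc}, \eqref{reroot} and Theorem \ref{geom},
\[
\|\Psi_0\|_1\le1+C\sum_j2^{(68-a)j}\le C.
\]
Apart from its first vertex, a tail has no contact with the part of the tree outside it, lags being distances in the tree. At most $2r$ such pairs are at distance $r$. So each tail and the rest of the tree satisfy $uI\le\log(1/p)+7$. Lemma \ref{BK} gives
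\[
\hP(y\in B_\ell,\,x\in B_L)\le e^{21}\sum_{z,z_1,z_2,z_3}\Psi_0(z_1,z_2,z_3)\,\tau_L(z+z_1)\,\tau_\ell(y-z-z_2)\,\tau_L(x-z-z_3).
\]
Sum over $y$, and let $\Psi(w)$ be $e^{21}$ times the sum of $\Psi_0$ over triples with $z_3-z_1=w$.
\end{proof}

Let $\omega,\omega'$ be independent with law $\hP$, and let primes refer to $\omega'$. Let $\cO$ be the union of $B_L\sm\{0\}$ and all trajectories of $\omega$ that visit a neighbour of a vertex of $B_L\sm\{0\}$. Note that $0\notin\cO$. Say that $\omega,\omega'$ are {\em separated} if
\[
\cO\cap B'_L=\emptyset,\qquad\sum_{x\in B_L\sm\{0\}}g(x)\le1,\qquad\sum_{x\in B'_L\sm\{0\}}g(x)\le1.
\]

\begin{lemma}\label{sep}
For $\ell\le L$, $\ \E[\,|B_\ell||B'_\ell|;\ \text{not separated}\,]=o(1)\,b(\ell)^2$.
\end{lemma}

\begin{proof}
By \eqref{mecke}, Markov's inequality and Lemma \ref{tree}, the expectation is at most $b(\ell)^2$ times
\begin{equation}\label{diagram}
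\sum_{x,y\ne0}R(x)\phi(x-y)R(y)+2\sum_{x\ne0}R(x)g(x).
\end{equation}
Expand each factor $\tau_L$ using $\tau_L\le1_{\{0\}}+\sum_{2^j\le L}T_j$. We have $\|T_j\|_1\le M2^j$, and so $\|T_j\|_2\le C2^{(1-a)j/2}$ by Theorem \ref{geom}. By Cauchy--Schwarz and Young's inequality, the terms whose largest index is $j$ contribute at most
\[
C(\|\phi\|_2+\|g\|_2)\,2^{3j}\|T_j\|_2\le Cd\,2^{(7-a)j/2}.
\]
The sum of this over $2^j>d^{1/10}$ is $o(1)$.

In the remaining terms, $R$ is replaced by a symmetric function of total mass at most $Cd^{1/5}$. Let $x,y\ne0$, and let $\s$ be a uniformly random signed permutation of the coordinates. If $|x-\s y|\le1$ then $\langle x,\s y\rangle\ge|x||y|/2$. Since $\E\langle x,\s y\rangle^2=|x|^2|y|^2/d$, this has probability at most $4/d$. Hence $\E\,\phi(x-\s y)\le Cu/d$. Also $g(x)\le C/d$. So these terms contribute at most $Cd^{2/5}u/d=o(1)$ to \eqref{diagram}.
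\end{proof}

Write $\chi_\ell(u)=\E_u|B_\ell|=p\,b(\ell)$.

\begin{lemma}\label{deriv}
If $H(M,4\ell)$ holds, then $-\dfrac{d}{du}\chi_{2\ell}(u)\ge\dfrac{\chi_\ell(u)^2}{5p}$.
\end{lemma}

\begin{proof}
For $y\in B_{2\ell}(x)$ let $\Piv(x,y)$ be the set of vertices lying on every vacant path of length at most $2\ell$ from $x$ to $y$. Otherwise let it be empty. A new trajectory through $\Piv(0,y)$ removes $y$ from $B_{2\ell}$. Hence $-\chi_{2\ell}'\ge\sum_y\E\Cp(\Piv(0,y))$.

Call a vertex $z$ of a finite set $A$ {\em isolated} if $\sum_{z'\in A}g(z-z')\le4$. Let $A_0$ be the set of isolated vertices and let $e_{A_0}$ be its equilibrium measure. Summing the identity $g*e_{A_0}=1$ over $A_0$ gives $|A_0|\le4\Cp(A_0)\le4\Cp(A)$. After re-rooting,
\begin{equation}\label{piv}
-\chi_{2\ell}'\ge\frac p4\sum_{x,y}\hP\big(0\text{ is an isolated vertex of }\Piv(x,y)\big).
\end{equation}

Fix $x$, and take $\omega,\omega'$ as above with $L=4\ell$. Let $A$ be the set of vertices joined to $x$ in $\omega$ by a vacant path of length at most $2\ell$ that avoids $0$. Find $A$ by testing $x$ and then, successively, all neighbours of vertices of $A$. Let $\omega''$ consist of the revealed trajectories of $\omega$ and those trajectories of $\omega'$ that miss all tested vertices. Then $\omega''$ has law $\hP$, and gives the same set $A$.

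Suppose $x\in B_\ell$, $y\in B'_\ell$, and $\omega,\omega'$ are separated. Then $A\subseteq B_L\sm\{0\}$, and the revealed trajectories lie in $\cO$. So $B'_\ell$ is vacant in $\omega''$ and $y\notin A$. In $\omega''$ there is thus a vacant path of length at most $2\ell$ from $x$ to $y$ inside $A\cup B'_\ell$, and every vacant path of length at most $2\ell$ from $x$ to $y$ uses $0$. Hence $0\in\Piv(x,y)\subseteq A\cup B'_\ell$, and $0$ is isolated because $g(0)\le2$.

By Lemma \ref{sep}, the sum in \eqref{piv} is at least $(1-o(1))b(\ell)^2$.
\end{proof}

\section{The phase transition. Proof of Theorems \ref{exps} and \ref{torus}}\label{main}

\subsection{The threshold and the sub-critical phase}

\begin{lemma}\label{crit}
There is an absolute constant $\delta>0$ such that if $H(100,\ell)$ holds and $b(\ell)\le\delta\ell$, then $H(100,\infty)$ holds and $\chi(u)<\infty$.
\end{lemma}

\begin{proof}
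Let $\ell=2^J$. As $b(\ell)\ge1$ we have $\ell\ge1/\delta$, so we may assume $J\ge8$. We show by induction that $H(100,2^j)$ holds and $f_j\le2\delta4^{J-j}$ for all $j\ge J-2$. For $j\le J$ this follows from $\|T_j\|_1\le b(\ell)$. For $j>J$, Theorem \ref{geom} and Lemma \ref{spread}(ii), with $L=2^{j-1}$, give
\[
f_j\le C(168\,\delta\,4^{J-j})^3+4^{-j}\le2\delta4^{J-j}
\]
if $\delta$ is small. Then $b(2^j)\le b(2^{j-1})+2^jf_j\le100\cdot2^j$. Finally $\chi\le1+\sum_j2^jf_j<\infty$.
\end{proof}

By \eqref{green} and \eqref{inter}, a set $A\ni0$ of bounded size has $\hP(A\subseteq\V)=(1+o(1))p^{|A|-1}$. Hence, for fixed $\ell$ and $p=o(1)$,
\begin{equation}\label{short}
(1-o(1))(2dp)^\ell\le b(\ell)\le(1+o(1))\sum_{i=0}^\ell(2dp)^i .
\end{equation}
The upper bound counts paths. For the lower bound, take the $2^\ell\binom d\ell$ points with $\ell$ coordinates equal to $\pm1$ and the rest zero, and apply Bonferroni's inequality to the $\ell!$ shortest paths to each.

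Let $\cU$ be the set of $u\in[1,2\log d]$ for which $H(100,\infty)$ holds and $\chi(u)<\infty$. At $u=2\log d$ we have $dp=o(1)$, so this level is in $\cU$ by \eqref{short} and Lemma \ref{crit}. By monotonicity $\cU$ is an interval. Let $u_c=\inf\cU$. Since $2dp\le100$ on $\cU$, we have $u_c\ge\log(d/50)$. We will see in Sections \ref{critical} and \ref{super} that $u_c=u_*$.

\begin{lemma}\label{boot}
For all $\ell$, $\ \delta\ell\le b_{u_c}(\ell)\le37\ell$. For $0<\e\le1$, $\ c_d/\e\le\chi(u_c+\e)\le5/\e$.
\end{lemma}

\begin{proof}
Let $u\in\cU$. Lemma \ref{deriv} applies for every $\ell$ at all levels in $[u,u+1]$. Integrate it and let $\ell\to\infty$. This shows that $-\chi'\ge\chi^2/(5p(u))$ almost everywhere on $[u,u+1]$. As $1/\chi$ is increasing,
\begin{equation}\label{chiup}
\chi(u+\e)\le5p(u)/\e\qquad(0<\e\le1).
\end{equation}
By \eqref{thin}, $b_u(\ell)\le e\,\chi(u+1/\ell)/p(u+1/\ell)\le5e^2\ell\le37\ell$. Letting $u\downarrow u_c$ gives both upper bounds.

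Suppose $b_{u_c}(\ell)<\delta\ell$ for some $\ell$. By continuity, the assumptions of Lemma \ref{crit} then hold at some level below $u_c$. This contradicts the definition of $u_c$. Finally, take $\ell\in(1/(2\e),1/\e]$. By \eqref{thin}, $\chi(u_c+\e)\ge p(u_c+\e)\,\delta\ell/e\ge c_d/\e$.
\end{proof}

Compare Lemma \ref{boot} with \eqref{short}, for arbitrarily large fixed $\ell$. We get $2d\,p(u_c)\to1$, and so $u_c=\log(2d)+o(1)$.

\subsection{The critical level}\label{critical}

Explore $\cC$ by testing vertices, and stop when it is exhausted or $k$ of its vertices have been found. This takes at most $1+2d|\cC|$ tests. Each test reveals a Poisson process on a set of trajectories of $\nu$-measure at most $1$. The relative entropy of its law at level $u'$ with respect to its law at level $u$ is at most
\[
u'\log(u'/u)-u'+u\le(u'-u)^2.
\]
Take $u'=u_c+\e$. By the chain rule and Lemma \ref{boot}, the relative entropy of the whole exploration is at most $C_d(u'-u)^2/\e$.

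For laws $P,Q$ and an event $E$, relative entropy is at least $(\sqrt{P(E)}-\sqrt{Q(E)})^2$. Markov's inequality at level $u'$ now gives
\[
\Pr_u(|\cC|\ge k)\le\frac{10}{\e k}+\frac{C_d(u'-u)^2}{\e}.
\]
First take $u=u_c$ and $\e=k^{-1/2}$. Then take $u=u_c-\e$ and let $k\to\infty$. We obtain
\begin{equation}\label{upper}
\Pr_{u_c}(|\cC|\ge k)\le C_dk^{-1/2},\qquad\theta(u_c-\e)\le C_d\,\e.
\end{equation}
In particular $u_*\le u_c$.

At level $u_c$, \eqref{upper} gives $\hE[|B_\ell|;\,|B_\ell|\le\eta\ell^2]\le C_d\sqrt\eta\,\ell$. Choose $\eta=\eta(d)$ so that this is at most $\delta\ell/2$. By Cauchy--Schwarz and Lemmas \ref{tree} and \ref{boot},
\[
\hP(|B_\ell|>\eta\ell^2)\ge\frac{(\delta\ell/2)^2}{C\ell^3}\ge\frac c\ell .
\]
Hence $\Pr_{u_c}(|\cC|\ge k)\ge c_dk^{-1/2}$.

\subsection{The super-critical phase}\label{super}

It remains to prove that $\theta(u_c-\e)\ge c_d\,\e$. We build an infinite component from a branching process of vacant balls. The radius doubles in each generation, which keeps the whole past polynomial in the current radius.

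\paragraph{Choice of levels.} Put $\lambda=6000/\delta^2$ and $M=37e^{4\lambda}$, and let $\ell\ge\lambda$. By \eqref{thin} and Lemma \ref{boot}, $H(M,4\ell)$ holds at all levels in $[u_c-\lambda/\ell,u_c]$. On this interval Lemmas \ref{deriv} and \ref{boot} give $-\chi_\ell'\ge p(u_c)\delta^2\ell^2/20$. Integrating,
\begin{equation}\label{growth}
100\,\ell\le b_{u_c-\lambda/\ell}(\ell)\le M\ell .
\end{equation}
Let $\ell_0$ be large in terms of $d$, and put $\ell_t=2^t\ell_0$ and $u_t=u_c-\lambda/\ell_t$. By monotonicity of $\theta$ it suffices to prove
\begin{equation}\label{goal}
\hP_{u_0}(|\cC|=\infty)\ge c/\ell_0 .
\end{equation}

\paragraph{The process.} Generation $0$ is one particle at the origin. Consider a particle of generation $t$ at a vertex $z$. Write $\ell=\ell_t$, and let $s$ be the largest power of two not exceeding $\ell^{1/4}$.

The particle has its own independent copy of the interlacements at level $u_t$, conditioned on $z$ being vacant. Its {\em ball} is $B_\ell(z)$ in this copy. It also {\em marks} each vertex other than $z$ independently with probability $1/\ell$. It performs a breadth-first search of its vacant set from $z$ to depth $\ell$, by testing vertices, but does not continue the search from marked vertices. Its {\em obstacle} is the union of the trajectories revealed.

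Call a marked vertex $y$ reached by the search {\em good} if the following hold.
\begin{enumerate}[(1)]
\item $y\notin B_s(z)$.
\item $B_s(y)$ contains no other marked vertex.
\item For a fresh copy at level $u_t$, conditioned on $y$ being vacant, and with the obstacle held fixed,
\[
\E'\big[|B'_{2\ell}(y)|;\ B'_{2\ell}(y)\text{ meets the obstacle}\big]\le2\ell.
\]
\end{enumerate}
If the ball of the particle meets the obstacle of its parent, it has no children. Otherwise it has a child at each good vertex.

\paragraph{Survival.} By \eqref{growth}, the expected number of marked vertices reached is at least $(b(\ell)-1)/(e\ell)\ge36$. The expected number failing (1) is at most $Ms/\ell\le1$. By re-rooting, Cauchy--Schwarz and Lemma \ref{tree}, the expected number failing (2) is at most
\[
\ell^{-2}\,\hE[|B_\ell||B_s|]\le C\ell^{-1/2}s^{3/2}\le1.
\]
The search is not continued from a marked $y$. So the obstacle lies in the set $\cO$ of Section \ref{pivotal}, centred at $y$ and with $L=4\ell$. By Markov's inequality, re-rooting and Lemma \ref{sep}, the expected number failing (3) is at most $o(1)\,b(2\ell)^2/(2\ell^2)\le1$.

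Levels increase with $t$. Hence condition (3) in the previous generation shows that, given the past, at most one child is lost in expectation because of the parent's obstacle.

Given the earlier generations, the particles of generation $t$ therefore have independent numbers of children, with means at least $4$. The second moments are at most $b(\ell)/\ell+\hE|B_\ell|^2/\ell^2\le C\ell_t$. Discard whole families at random so that each mean is exactly $4$, and let $N_t$ be the resulting generation size. Then $N_t/4^t$ is a martingale of mean $1$, with second moment at most $1+C\sum_t\ell_t4^{-t}\le C\ell_0$. So the process survives with probability at least $c/\ell_0$.

\paragraph{Collisions.} Let $z$ be a particle of generation $t\ge1$. Let $x$ be a particle of generation at most $t$, other than $z$ and its parent. They {\em collide} if the ball of $z$ meets the obstacle of $x$.

To count collisions, enlarge the process so that every marked vertex in a ball is a child. Take $\ell,s$ from generation $t-1$. By (1) and (2), we need only count pairs with the following property in the copy belonging to the parent of $z$. If $x$ is a sibling of $z$, they are joined by a vacant path with length in $(s,2\ell]$. If not, $z$ is joined to its parent by such a path. All the requirements on the pair are now increasing in the vacant sets.

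Let $F(w)$ be the expected number of quadruples $(x,z,x',z')$, where $x,z$ is such a pair, $x'$ and $z'$ lie in their respective balls, and $z'-x'=w$. By \eqref{mecke} in the copy belonging to $x$, the expected number of collisions in generation $t$ is at most $\sum_w\phi(w)F(w)$.

In the enlarged process the size of generation $t$ has second moment at most $C\ell_0M^{2t}$. With Lemma \ref{tree}, this shows that the total size of the balls up to generation $t$ has second moment at most $\ell_t^{C_1}$, where $C_1$ depends only on $M$. Thus $\|F\|_1\le\ell_t^{C_1}$.

Now apply Theorem \ref{geom} with an exponent $a$, and use the independence of different copies. The non-sibling part of $F$ is at most the convolution of $\sum_{s<2^j\le2\ell}T_j$ with a function of mass at most $\ell_t^{C_1+2}$. The sibling part is at most the convolution of a function of this mass with
\[
w\mapsto\hE\big[|B_\ell|;\ \text{a vacant path with length in $(s,2\ell]$ joins $0$ to }w\big].
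\]
By Cauchy--Schwarz the last function is at most $C\ell^{3/2}s^{-a/2}$. Hence $\|F\|_\infty\le\ell_t^{C_1+4-a/8}$. As $\|\phi\|_2\le d\le\ell_0$, we can choose $a$, depending only on $M$, so that
\[
\sum_w\phi(w)F(w)\le\|\phi\|_2\big(\|F\|_1\|F\|_\infty\big)^{1/2}\le\ell_t^{-2}.
\]
So the process survives without any collision with probability at least $c/\ell_0-2/\ell_0^2$.

\paragraph{Coupling.} Run the searches one after another, generation by generation. Thin each copy independently to level $u_0$. Whenever a vertex is tested, put into $\omega$ those trajectories of the current thinned copy that visit it and miss all previously tested vertices, the origin being counted as tested. The position of a particle has already been tested by its parent, so the conditioning of its copy has no effect on these trajectories. At the end, add an independent Poisson process at level $u_0$ of trajectories missing all tested vertices. Then $\omega$ has law $\hP_{u_0}$.

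A vertex reached by a search is vacant in $\omega$ unless it lies in an earlier obstacle. Suppose there are no collisions. Then the ball of any particle with a child misses all earlier obstacles, so by induction all vertices reached by its search belong to $\cC$. By (1), in generation $t$ there are at least $\ell_t^{1/4}/2$ of them. Survival therefore implies $|\cC|=\infty$, which proves \eqref{goal}.

It follows that $u_*=u_c$, and the proof of Theorem \ref{exps} is complete. \qed

\subsection{Proof of Theorem \ref{torus}}

The event that a component has at least $k$ vertices is local. By Theorem \ref{known}(ii), the expected proportion of vertices in such components at step $\lfloor un\rfloor$ tends to $\Pr_u(|\cC|\ge k)$. Letting $k\to\infty$ gives $\limsup\E|C_1(un)|/n\le\theta(u)$. Parts (ii) and (iii) now follow from Theorem \ref{exps}. For $u<u_*$, the same bound and Theorem \ref{known}(iii) show that $|C_1(un)|/n\to\theta(u)$ in probability. Part (i) follows from Theorem \ref{exps}(iii). \qed

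\section{Appendix: Proof of Lemma \ref{flat}}

We use two results of additive combinatorics, for which see \cite{TV}.

{\em The Balog--Szemer\'edi--Gowers theorem.} For each $\rho>0$ there is $Q=Q(\rho)$ with the following property. If $A$ is a finite nonempty subset of an abelian group and $\|1_A*1_A\|_2^2\ge\rho|A|^3$, then some $A'\subseteq A$ has $|A'|\ge|A|/Q$ and $|A'+A'|\le Q|A'|$.

{\em Freiman's lemma.} A finite set $A'$ of affine dimension $r$ in a real vector space has $|A'+A'|\ge(r+1)|A'|-r(r+1)/2$. As $|A'|\ge r+1$, this is at least $(r+1)|A'|/2$.

\medskip
Fix $0<\eta<1$. Assume $\|f\|_1=1$, and put $h=\|f\|_2^2$. Write $f=f_1+f_2+f_3$, where $f_1$ is the restriction of $f$ to $\{f>h/\eta\}$ and $f_3$ is its restriction to $\{f<\eta^2h\}$. Then $\|f_1\|_1\le\eta$ and $\|f_3\|_2\le\eta\sqrt h$. By Young's inequality,
\[
\|f*f\|_2\le\|f_2*f_2\|_2+4\eta\sqrt h .
\]
It is enough to show that $\|f_2*f_2\|_2\le\eta\sqrt h$ when $d$ is large in terms of $\eta$.

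Suppose not. The support $A$ of $f_2$ is symmetric, does not contain $0$, and has $|A|\le1/(\eta^2h)$. Since $f_2\le h/\eta$,
\[
\|1_A*1_A\|_2^2\ge\eta^6h^{-3}\ge\eta^{12}|A|^3 .
\]
Let $Q=Q(\eta^{12})$. By the two results above, at least $|A|/Q$ points of $A$ lie in a linear subspace $U$ of dimension at most $2Q$.

Let $x\ne0$, and let $\s$ be a uniformly random signed permutation. The squared length of the projection of $\s x$ on $U$ has mean $|x|^2\dim U/d$. Hence $\Pr(\s x\in U)\le2Q/d$. As $A$ is a union of orbits, $|A\cap U|\le2Q|A|/d$. This is a contradiction once $d>2Q^2$. \qed

\begin{thebibliography}{99}\small
\bibitem{AN} M. Aizenman and C. M. Newman, Tree graph inequalities and critical behavior in percolation models, {\em J. Stat. Phys.} 36 (1984).
\bibitem{BA} D. J. Barsky and M. Aizenman, Percolation critical exponents under the triangle condition, {\em Ann. Probab.} 19 (1991).
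\bibitem{BS} I. Benjamini and A.-S. Sznitman, Giant component and vacant set for random walk on a discrete torus, {\em J. Eur. Math. Soc.} 10 (2008).
\bibitem{BK} J. van den Berg and H. Kesten, Inequalities with applications to percolation and reliability, {\em J. Appl. Probab.} 22 (1985).
\bibitem{CD} Z. Cai and J. Ding, One-arm exponent of critical level-set for metric graph Gaussian free field in high dimensions, {\em Probab. Theory Related Fields} (2025).
\bibitem{CT} J. \v{C}ern\'y and A. Teixeira, Critical window for the vacant set left by random walk on random regular graphs, arXiv:1101.1978.
\bibitem{CTW} J. \v{C}ern\'y, A. Teixeira and D. Windisch, Giant vacant component left by a random walk in a random $d$-regular graph, arXiv:1012.5117.
\bibitem{CDPR} C. Chalhoub, A. Drewitz, A. Pr\'evost and P.-F. Rodriguez, Universality classes for percolation models with long-range correlations, preprint (2024).
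\bibitem{CF1} C. Cooper and A. Frieze, Component structure of the vacant set induced by a random walk on a random graph, arXiv:1005.1564.
\bibitem{CF2} C. Cooper and A. Frieze, Vacant sets and vacant nets: Component structures induced by a random walk, arXiv:1404.4403.
\bibitem{DM} V. Dewan and S. Muirhead, Upper bounds on the one-arm exponent for dependent percolation models, {\em Probab. Theory Related Fields} 185 (2023).
\bibitem{DPR} A. Drewitz, A. Pr\'evost and P.-F. Rodriguez, Critical exponents for a percolation model on transient graphs, {\em Invent. Math.} 232 (2023).
\bibitem{DGRST} H. Duminil-Copin, S. Goswami, P.-F. Rodriguez, F. Severo and A. Teixeira, Phase transition for the vacant set of random walk and random interlacements, arXiv:2308.07919.
\bibitem{DMPS} H. Duminil-Copin, A. Markar, R. Panis and G. Slade, A random walk approach to high-dimensional critical phenomena, arXiv:2605.21438.
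\bibitem{EK} D. Elboim and G. Kozma, Once-reinforced random walk in high dimensions, arXiv:2601.17972.
\bibitem{ES} D. Elboim and A. Sly, Infinite cycles in the interchange process in five dimensions, preprint (2022).
\bibitem{HS} T. Hara and G. Slade, Mean-field critical behaviour for percolation in high dimensions, {\em Comm. Math. Phys.} 128 (1990).
\bibitem{Hut} T. Hutchcroft, On the derivation of mean-field percolation critical exponents from the triangle condition, {\em J. Stat. Phys.} 189 (2022).
\bibitem{KN} G. Kozma and A. Nachmias, The Alexander--Orbach conjecture holds in high dimensions, {\em Invent. Math.} 178 (2009).
\bibitem{Sap} A. Sapozhnikov, Upper bound on the expected size of the intrinsic ball, {\em Electron. Commun. Probab.} 15 (2010).
\bibitem{SS} V. Sidoravicius and A.-S. Sznitman, Percolation for the vacant set of random interlacements, {\em Comm. Pure Appl. Math.} 62 (2009).
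\bibitem{Sz} A.-S. Sznitman, Vacant set of random interlacements and percolation, {\em Ann. of Math.} 171 (2010).
\bibitem{Sz2} A.-S. Sznitman, On the critical parameter of interlacement percolation in high dimension, {\em Ann. Probab.} 39 (2011).
\bibitem{TV} T. Tao and V. Vu, {\em Additive Combinatorics}, Cambridge University Press (2006).
\bibitem{Tei} A. Teixeira, Interlacement percolation on transient weighted graphs, {\em Electron. J. Probab.} 14 (2009).
\bibitem{Wei} A. Weinrib, Long-range correlated percolation, {\em Phys. Rev. B} 29 (1984).
\bibitem{Win} D. Windisch, Random walk on a discrete torus and random interlacements, {\em Electron. Commun. Probab.} 13 (2008).
\end{thebibliography}

\end{document}
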